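# The Arrhenius law for differential forms with arbitrary and tilted potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Peutrec, Nier and Viterbo conjectured that, for every smooth or Lipschitz function on a closed manifold, the exponentially small eigenvalues of the Witten Laplacian are given in all degrees by the persistence bar code. We prove this for all continuous functions and extend it to closed one-forms that are not exact. For Lipschitz functions in dimension $n$, the error in the exponential rate is $O(h^{1/(n+1)})$, uniformly over the spectrum, and this exponent is optimal for $n\ge4$. For closed Morse one-forms we obtain the Eyring–Kramers prefactors in every degree, without genericity assumptions. The method extends to all degrees the spanning-tree analysis of tilted potentials due to Baryshnikov and Kvalheim.

## 1. Introduction

### 1.1 The problem and previous results

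Let $(M,g)$ be a closed connected Riemannian $n$-manifold. The Witten Laplacian of $f:M\to\mathbb R$ is the Laplacian of the differential $hd+df\wedge$, where $h>0$. The bar code of $f$ in degree $p$ is that of the persistence module $t\mapsto H_p(\{f<t\};\mathbb R)$. The following is the "Main Conjecture" of [LNV2, §1.1].

**Conjecture (Le Peutrec–Nier–Viterbo).** *Let $f$ be $C^\infty$, or even Lipschitz, and let $\ell>0$. For small $\varepsilon>0$ and then small $h$, the eigenvalues on $p$-forms below $e^{-2(\ell+\varepsilon)/h}$ correspond bijectively to the bars longer than $\ell$ that have degree $p$, or are finite and have degree $p-1$. The eigenvalue $\lambda$ attached to a bar of length $L$ satisfies $h\log\lambda\to-2L$.*

The best results known to us are the following.

- **Degree zero.** Holley, Kusuoka and Stroock [HKS] determine the spectral gap for every smooth $f$, up to powers of $h$. Sharp prefactors are known for generic Morse functions [BGK, HKN] and for all Morse functions [Mi].
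- **All degrees.** Sharp prefactors are known for generic Morse functions [LNV1]. In [LNV2] the conjecture is proved when $f$ has finitely many critical values, including the Lipschitz subanalytic case. Prefactors are computed there in further cases.
- **Non-exact closed Morse forms.** For metrics that are flat near the zeros, Burghelea and Haller [BH] identify the small spectral complex with the Novikov complex, assuming a volume growth bound for unstable manifolds. Álvarez López, Kordyukov and Leichtnam [AKL] give upper and lower bounds for the small eigenvalues. They assume the same flatness, and that the least action of a trajectory leaving a zero depends only on the index of that zero.

### 1.2 Setting

Let $\tilde M\to M$ be a connected regular covering whose deck group is a subgroup $\Gamma\subset\mathbb R$. A **tilted potential** is a continuous function $f:\tilde M\to\mathbb R$ with $f(\gamma x)=f(x)+\gamma$. When $\Gamma=0$, this is a continuous function on $M$. The primitive of any closed one-form is a tilted potential, with $\Gamma$ its group of periods. Put
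$$\operatorname{osc}(\delta)=\sup\{|f(x)-f(y)|:\operatorname{dist}(x,y)\le\delta\}.$$
This function is subadditive and tends to $0$ with $\delta$.

**Eigenvalues.** Consider real forms $\omega$ on $\tilde M$ with $\gamma^*\omega=e^{\gamma/h}\omega$, normed by
$$\|\omega\|^2=\int_M|\omega|^2e^{-2f/h}.$$
Give $d$ its maximal domain and set $\Delta_h=h^2(dd^*+d^*d)$. For Lipschitz $f$, the map $\omega\mapsto e^{-f/h}\omega$ identifies $\Delta_h$ with the Witten Laplacian on $M$.

For fixed $h$, the norm is equivalent to the one given by a smooth tilted potential. Hence $d$ has closed range and finite-dimensional cohomology, and $d^{-1}:\operatorname{im}d\to(\ker d)^\perp$ is compact. For $0\le p<n$, let
$$0<\lambda_1^{(p)}(h)\le\lambda_2^{(p)}(h)\le\cdots$$
be the positive eigenvalues of $h^2d^*d$ on $p$-forms. The positive spectrum of $\Delta_h$ on $p$-forms consists of the $\lambda_j^{(p)}$ and the $\lambda_j^{(p-1)}$.

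**Bar lengths.** For a linear map $d$ between normed spaces over a valued field, define the **filling numbers**
$$\varphi_j(d)=\sup_{\substack{V\subset\operatorname{im}d\\ \dim V=j}}\ \inf_{0\ne z\in V}\frac{\operatorname{fill}(z)}{\|z\|},\qquad \operatorname{fill}(z)=\inf_{dc=z}\|c\|.$$
Set $\varphi_j=0$ if there is no such $V$.

Let $\Lambda$ be the Novikov field of real series $a=\sum a_iT^{t_i}$ with real exponents $t_i\to+\infty$. Write $v(a)$ for the least exponent and $|a|=e^{-v(a)}$. Let
$$S_*=\Lambda\otimes_{\mathbb R[\Gamma]}C_*(\tilde M;\mathbb R)$$
be the singular chain complex, with the relation $\gamma s=T^{-\gamma}s$. For singular simplices $s$ in distinct $\Gamma$-orbits, set
$$\Big\|\sum a_ss\Big\|=\max_s|a_s|\,e^{\max_sf}.$$
With $\log^+t=\log\max(1,t)$, define
$$\ell_j^{(p)}=\log^+\varphi_j(\partial:S_{p+1}\to S_p).$$
These are the generalized boundary depths of Usher and Zhang [UZ], applied to singular chains. The dimensions $\dim_\Lambda H_p(S)$ are the Novikov numbers.

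### 1.3 New results

**Theorem A.** *Let $f$ be any tilted potential, let $0\le p<n$, and set*
$$\mathcal E(h)=\sup_{j\ge1}\Big|\frac h2\log^+\frac1{\lambda_j^{(p)}(h)}-\ell_j^{(p)}\Big|.$$

*(a) $\mathcal E(h)\to0$ as $h\to0$. For small $h$, the dimension of $\ker\Delta_h$ in each degree is the Novikov number.*

*(b) There are $C,c,\delta_0>0$, depending only on $(M,g)$, such that*
$$\mathcal E(h)\le C\big(\operatorname{osc}(\delta)+h\delta^{-n}+h\log(1/h)\big)\tag{1}$$
*for $\delta\le\delta_0$ and $h\le1/2$, provided that $\Gamma=0$, or that $\Gamma=\gamma_0\mathbb Z$ and $h\delta^{-n}\le c\gamma_0$. In particular, if $\Gamma$ is trivial or cyclic and $f$ is $\theta$-Hölder, $0<\theta\le1$, then $\mathcal E(h)=O(h^{\theta/(n+\theta)})$.*

*(c) If $\Gamma=0$, then $\ell_j^{(p)}$ is the length of the $j$-th longest finite bar of degree $p$, or $0$ if there are fewer than $j$ such bars.*

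**Corollary.** *The conjecture of Le Peutrec, Nier and Viterbo holds for every continuous $f$.*

In degree zero, the bounds of [HKS] give an error $O(h\log(1/h))$ for the spectral gap. No such bound holds for forms.

**Theorem B.** *Let $n\ge4$.*

*(a) For each $\theta\in(0,1]$ there is a $\theta$-Hölder function on $M$, with no finite bar of degree one, such that for all small $h$*
$$h\log\frac1{\lambda_1^{(1)}(h)}\ge c\,h^{\theta/(n+\theta)}|\log h|^{-2n}.$$
*Thus the exponent in Theorem A(b) is optimal.*

*(b) There is $f\in C^\infty(M)$, with no finite bar of degree one, such that $\lambda_1^{(1)}(h)=O(h^m)$ for every $m$.*

Now suppose that $\alpha=df$ is a smooth closed Morse one-form, exact or not. Let $Z_p$ be its set of zeros of index $p$. For $x\in Z_p$, let $\mu_1,\dots,\mu_p<0<\mu_{p+1},\dots,\mu_n$ be the Hessian eigenvalues with respect to $g$, and put
$$w(x)=\Big(\frac{|\mu_1\cdots\mu_p|}{\mu_{p+1}\cdots\mu_n}\Big)^{1/2}.$$

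Choose an auxiliary metric $g'$ such that $(\alpha,g')$ is a Morse–Smale pair; one exists by [BH, Propositions 1 and 2]. The Novikov matrix is
$$\mathsf N(y,x)=\sum_\gamma\pm\,T^{A(\gamma)}\in\Lambda,\qquad y\in Z_{p+1},\ x\in Z_p.$$
The sum runs over trajectories of $-\operatorname{grad}_{g'}\alpha$ from $y$ to $x$, with their usual signs, and $A(\gamma)=-\int_\gamma\alpha>0$.

Let $r$ be the rank of $\mathsf N$. For $1\le k\le r$, let $V_k$ be the least valuation of a $k\times k$ minor. Let $a_{I,J}\in\mathbb Z$ be the coefficient of $T^{V_k}$ in the minor with rows $I$ and columns $J$. Set $V_0=0$, $\Theta_0=1$, and
$$b_k=V_k-V_{k-1},\qquad \Theta_k=\sum_{|I|=|J|=k}a_{I,J}^2\,\frac{\prod_{y\in I}w(y)}{\prod_{x\in J}w(x)}>0.$$
By Lemma 2 below, $0<b_1\le\dots\le b_r$.

**Theorem C.** *For every closed Morse one-form and every metric $g$, we have $\ell_j^{(p)}=b_{r+1-j}$ for $j\le r$, and $\lambda_{r+1}^{(p)}(h)\ge ch$ for small $h$. If $b_{k+1}=\dots=b_{k+m}=b$ is a maximal run of equal values, the corresponding $m$ eigenvalues are*
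$$\frac h\pi\,(z_i+o(1))\,e^{-2b/h},\qquad i=1,\dots,m,$$
*where $z_1,\dots,z_m>0$ are the roots of*
$$\Theta_kz^m-\Theta_{k+1}z^{m-1}+\dots+(-1)^m\Theta_{k+m}.$$

No convergence of the series $\mathsf N(y,x)$ is assumed.

### 1.4 Method and credit

Baryshnikov and Kvalheim [BK] compute the flux of a diffusion in a tilted potential. They replace the diffusion by a weighted graph that remembers the periods of paths, and write the flux as a ratio of sums over cycle-rooted and rooted spanning trees. The dominant terms give a difference of two minimal weights, which they interpret as a persistence length on a covering space.

We carry out this scheme for eigenvalues in all degrees. The graph becomes a nerve that remembers periods. The tree sums become sums of squared minors, as in the matrix-tree theorems of Kalai [Ka] and Forman [Fo]. The difference of minimal weights becomes $V_k-V_{k-1}$. For a fixed matrix, the relation between invariant factors and singular values also appears in [KM].

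We also use Dodziuk's min–max principle [Do], a homotopy argument of Gromov and Shubin [GS], and Weil's double complex, which Mantuano [Ma] used for unweighted spectra. Section 6 uses integration over unstable manifolds, as in [HS, BZ, BH].

For $\Gamma=0$, the qualitative limit can alternatively be deduced from [LNV2] by Morse approximation, because formula (2) below implies $|h\log\lambda_j(f)-h\log\lambda_j(f')|\le4\|f-f'\|_\infty$. Our proof is independent of [LNV2], and it also gives the remainder and the tilted case.

## 2. Filling numbers

Let $\mathcal D_h$ be the de Rham complex of §1.2 with the graph norm $(\|\omega\|^2+\|d\omega\|^2)^{1/2}$. An exact form $z$ has graph norm $\|z\|$, and $\operatorname{fill}(z)^2=\|d^{-1}z\|^2+\|z\|^2$. The Courant–Fischer principle for the compact operator $d^{-1}$ gives
$$\varphi_j(d:\mathcal D_h^p\to\mathcal D_h^{p+1})=\big(1+h^2/\lambda_j^{(p)}\big)^{1/2}.\tag{2}$$

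Call two normed complexes **$K$-equivalent**, $K\ge1$, if they are homotopy equivalent through maps and homotopies of norm at most $K$. We only require this in degrees at most $n+1$.

**Lemma 1.** *For $K$-equivalent complexes, the corresponding numbers $\log^+\varphi_j$ differ by at most $2\log K+\log2$. For ultrametric norms, the term $\log2$ can be omitted.*

*Proof.* Let $u:A\to B$ and $u':B\to A$ be the chain maps, with $1-u'u=dH+Hd$. If $z\in\operatorname{im}d_A$, then $z=u'uz+dHz$. Hence
$$\operatorname{fill}_A(z)\le K\operatorname{fill}_B(uz)+K\|z\|.$$
Let $V\subset\operatorname{im}d_A$ have dimension $j$. If $u|_V$ has a kernel, take $z$ in that kernel. Otherwise apply the definition of $\varphi_j(d_B)$ to $uV$. In both cases the infimum over $V$ is at most $K^2\varphi_j(d_B)+K$. For ultrametric norms, the sum is replaced by a maximum. Now exchange $A$ and $B$. ∎

**Lemma 2.** *Let $D$ be a matrix of rank $r$ over $\Lambda$. Let $V_k$ be the least valuation of its $k\times k$ minors, with $V_0=0$, and put $b_k=V_k-V_{k-1}$. Then $b_1\le\dots\le b_r$. For the maximum norms, both $D$ and its transpose have $\varphi_j=e^{b_{r+1-j}}$ for $j\le r$, and $\varphi_j=0$ for $j>r$.*

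*Proof.* Perform Gaussian elimination, always pivoting on an entry of least valuation. The row and column operations are isometries and preserve every $V_k$. They reduce $D$ to a diagonal matrix whose nonzero entries are powers of $T$ with nondecreasing exponents. These exponents must be the $b_k$.

For the diagonal matrix, the span of the last $j$ coordinates of the image gives $\varphi_j\ge e^{b_{r+1-j}}$. Every $j$-dimensional subspace of the image contains a nonzero vector whose last $j-1$ coordinates vanish. This gives the opposite inequality. ∎

For a real matrix $G$ of rank $r$, let $\nu_1\ge\dots\ge\nu_r>0$ be the positive eigenvalues of $G^tG$. For the Euclidean norms, $\varphi_j(G)=\nu_{r+1-j}^{-1/2}$ when $j\le r$. Write $e_k$ for the $k$-th elementary symmetric function. We will use the Cauchy–Binet formula and an elementary bound:
$$e_k(\nu)=\sum_{|I|=|J|=k}(\det G_{I,J})^2,\qquad \nu_1\cdots\nu_k\le e_k(\nu)\le2^r\nu_1\cdots\nu_k.\tag{3}$$

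## 3. A finite model that remembers periods

In this section and the next, $C$ and $c$ depend only on $(M,g)$, and $\delta\le\delta_0(M,g)$.

### 3.1 The cover

Take a maximal $\delta$-separated set $\{x_i\}\subset M$. For a set $\sigma$ of indices, let
$$\rho_\sigma=\min_y\max_{i\in\sigma}\operatorname{dist}(y,x_i).$$
By volume comparison, at most $C\delta^{-n}$ sets have $\rho_\sigma<3\delta$. With $\eta=c\delta^{n+1}$, we can therefore choose $\rho\in[2\delta,3\delta]$ so that no $\rho_\sigma$ lies in $(\rho-\eta,\rho)$.

Put $U_i=B(x_i,\rho)$ and $U_\sigma=\bigcap_{i\in\sigma}U_i$. This cover has the following properties.

- Each $U_i$ meets at most $C$ others, and the nerve $\mathcal N$ has $|\mathcal N|\le C\delta^{-n}$ simplices.
- Every nonempty $U_\sigma$ contains a ball of radius $\eta$, by the choice of $\rho$.
- Every nonempty $U_\sigma$ is convex in normal coordinates at any of its centres. Indeed, the relevant squared distance functions have Euclidean Hessian $2I+O(\delta)$ there.
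- There is a smooth partition of unity $\chi_i$, compactly supported in the $U_i$, with $|d\chi_i|\le C/\delta$.

Lift the cover to $\tilde M$. Its nerve $\tilde{\mathcal N}$ is a $\Gamma$-covering of $\mathcal N$. For $\sigma\in\tilde{\mathcal N}$, let $f_\sigma$ be the maximum of $f$ over the centres of its vertices.

### 3.2 The matrix

In $\Lambda\otimes_{\mathbb R[\Gamma]}C_*(\tilde{\mathcal N})$, the element $T^{f_\sigma}\sigma$ does not depend on the lift of $\sigma$. These elements form a basis, and we use the maximum norm in this basis. The boundary map from degree $p+1$ to degree $p$ is the transpose of a matrix $D$ whose nonzero entries are
$$D(\tau,\sigma)=\pm\,T^{f_\tau-f_\sigma}.\tag{4}$$
Here the lifts are chosen so that $\sigma$ is a face of $\tau$.

Next consider real cochains $a$ on $\tilde{\mathcal N}$ with $a(\gamma\sigma)=e^{\gamma/h}a(\sigma)$. Give them the Euclidean norm in the coordinates $e^{-f_\sigma/h}a(\sigma)$. Their coboundary matrix is
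$$D_h=D|_{T=e^{-1/h}}.$$
So one matrix describes both finite complexes.

**Proposition 3.** *The complex $S_*$ is $e^{C\operatorname{osc}(\delta)}$-equivalent to the finite $\Lambda$-complex. The complex $\mathcal D_h$ is $\delta^{-C}e^{C\operatorname{osc}(\delta)/h}$-equivalent to the finite real complex.*

*Proof.* **Algebraic step.** Let $E$ be a first-quadrant double complex with anticommuting differentials $d_0,d_1$ and total differential $\mathbf d=d_0+d_1$. Suppose that $(E,d_0)$ contracts onto a complex $A$. This means that there are maps $\iota:A\to E$ and $q:E\to A$, concentrated in $d_0$-degree zero, and an operator $H$ of bidegree opposite to $d_0$, with
$$q\iota=1,\qquad d_0H+Hd_0=1-\iota q.$$
For cochain complexes assume that $\iota$ is a chain map, and for chain complexes assume that $q$ is. Put
$$P=1-\mathbf dH-H\mathbf d=\iota q-(d_1H+Hd_1).$$
Then $P^m$ is a chain map, homotopic to the identity through $H(1+P+\dots+P^{m-1})$.

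In the cochain case, $P$ lowers every positive $d_0$-degree and equals $\iota q$ in $d_0$-degree zero. In total degrees below $m$, it follows that $P^m=\iota qP^m$ and $P^m\iota=\iota$. So $qP^m$ is a homotopy inverse of $\iota$.

In the chain case, $qP=q$, and $P$ lowers the $d_1$-degree on $\ker q$. In total degrees below $m$, it follows that $P^m=P^m\iota q$. So $P^m\iota$ is a homotopy inverse of $q$.

Take $m=n+3$. All the maps and homotopies are then sums of a bounded number of products, each with a bounded number of factors $\iota,q,H,d_0,d_1$.

**Forms.** Take the equivariant Čech–de Rham double complex of the lifted cover, with squared norm
$$\sum_{\sigma\in\tilde{\mathcal N}/\Gamma}e^{-2f_\sigma/h}\big(\|\omega_\sigma\|^2_{L^2(U_\sigma)}+\|d\omega_\sigma\|^2_{L^2(U_\sigma)}\big).$$
In the Čech direction it contracts onto $\mathcal D_h$. Here $\iota$ is restriction, $q\omega=\sum_i\chi_i\omega_i$, and $(H\omega)_\sigma=\sum_i\chi_i\omega_{i\sigma}$.

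In the de Rham direction it contracts onto the finite real complex. To see this, choose a smooth probability density $\beta$, compactly supported in the convex set $U_\sigma$, with $\beta\le C\eta^{-n}$. Let $\iota$ be the inclusion of constants and $q$ the $\beta$-average of a function. Let $H$ be the Poincaré cone operator, averaged over cone points with density $\beta$. It satisfies the contraction identity on the maximal domain, and
$$|H\omega(x)|\le C\|\beta\|_\infty(\operatorname{diam}U_\sigma)^n\int_{U_\sigma}\frac{|\omega(z)|}{|x-z|^{n-1}}\,dz$$
(see [IL, §4]). Hence its $L^2$ norm is at most $\delta^{-C}$. The identity $dH=1-\iota q-Hd$ gives a bound of the same form in the graph norm.

Make all choices on $M$ and lift them. Each operator couples a simplex to at most $C$ others, all within distance $C\delta$. Including the weights, its norm is therefore at most $\delta^{-C}e^{C\operatorname{osc}(\delta)/h}$. Applying the algebraic step in both directions proves the assertion for $\mathcal D_h$.

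**Chains.** Use the double complex $\bigoplus_{\sigma\in\tilde{\mathcal N}}C_*(U_\sigma;\mathbb R)$. Coning in each convex set $U_\sigma$ contracts it onto $C_*(\tilde{\mathcal N})$.

Call a singular simplex $s$ small if it lies in some $U_i$. The generators $(\sigma,s)$ with $s$ fixed span the chain complex of the full simplex on $\{i:s\subset U_i\}$. Coning this simplex to one of its vertices contracts the double complex onto the small singular chains. Barycentric subdivision gives a homotopy equivalence between small chains and all chains that does not enlarge supports.

All these choices can be made equivariantly. The resulting maps and homotopies send each generator to a real combination of generators within distance $C\delta$. Nonzero real numbers have absolute value one in $\Lambda$. After tensoring with $\Lambda$, the ultrametric inequality therefore bounds all their norms by $e^{C\operatorname{osc}(\delta)}$. ∎

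## 4. Proof of Theorem A

Every row of $D$ has $p+2$ nonzero entries. Thus each minor is a finite sum $\sum_t a_tT^t$ with
$$a_t\in\mathbb Z,\qquad \sum_t|a_t|\le B:=(n+2)^{|\mathcal N|}.$$
Call $h$ **admissible** if, in every degree $p\le n$, each nonzero minor of $D$ satisfies
$$\tfrac12e^{-t_0/h}\le|\det(D_h)_{I,J}|\le Be^{-t_0/h},\qquad t_0=v(\det D_{I,J}).\tag{5}$$
The upper bound always holds. For the lower bound, note that the leading coefficient is a nonzero integer. Also, by (4), all exponents in one minor lie in one coset of $\Gamma$. There are three cases.

- If $\Gamma=0$, each nonzero minor is a monomial, so every $h$ is admissible.
- If $\Gamma=\gamma_0\mathbb Z$, it suffices that $Be^{-\gamma_0/h}\le1/2$. This holds when $h\delta^{-n}\le c\gamma_0$.
- For any $\Gamma$ and fixed $\delta$, all small $h$ are admissible, because there are finitely many minors.

Let $h$ be admissible. Then $D$ and $D_h$ have the same rank $r$. Since this holds in every degree, Proposition 3 shows that the dimensions of $\ker\Delta_h$ are the Novikov numbers.

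Let $V_k,b_k$ be associated with $D$ as in Lemma 2, and let $\nu_k$ be associated with $D_h$. The sum in (3) has at most $2^{|\mathcal N|}$ terms, all nonnegative. By (3) and (5),
$$\Big|\frac h2\log(\nu_1\cdots\nu_k)+V_k\Big|\le Ch|\mathcal N|,\qquad 0\le k\le r.$$
Subtracting the estimates for $k$ and $k-1$ gives
$$\Big|\frac h2\log\frac1{\nu_k}-b_k\Big|\le Ch\delta^{-n}.$$
Consequently, for every $j\ge1$,
$$\big|h\log^+\varphi_j(D_h)-\log^+\varphi_j(D)\big|\le Ch\delta^{-n}.\tag{6}$$

Proposition 3, Lemma 1 and (2) give, again for every $j$,
$$\big|\log^+\varphi_j(D)-\ell_j^{(p)}\big|\le C\operatorname{osc}(\delta),\tag{7}$$
$$\Big|\frac h2\log\Big(1+\frac{h^2}{\lambda_j^{(p)}}\Big)-h\log^+\varphi_j(D_h)\Big|\le C\operatorname{osc}(\delta)+Ch\log\frac1\delta.\tag{8}$$
Finally, for all $\lambda>0$ and $h\le1$,
$$|\log(1+h^2/\lambda)-\log^+(1/\lambda)|\le\log2+2\log(1/h).$$

Together these estimates prove (1) for every admissible $h\le1/2$. Letting $h\to0$ and then $\delta\to0$ proves (a). The first two cases above give (b), and the Hölder estimate follows on taking $\delta=h^{1/(n+\theta)}$.

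For (c), let $\Gamma=0$ and filter $\mathcal N$ by $f_\sigma$. Filtration-preserving changes of basis put its boundary matrix into Barannikov's normal form [Ba]. After the rescaling in (4), these changes of basis are isometries over $\Lambda$. Hence the positive $b_k$ are exactly the finite bar lengths of the filtered nerve.

The real chain maps and homotopies in Proposition 3 raise the filtration by at most $C\operatorname{osc}(\delta)$. So the persistence modules of $f$ and of the nerve are $C\operatorname{osc}(\delta)$-interleaved. Both modules are q-tame, and the stability theorem [CSGO] bounds their bottleneck distance by the same amount. Their $j$-th longest finite bars therefore differ in length by at most $2C\operatorname{osc}(\delta)$. Combine this with (7) and let $\delta\to0$. ∎

*Proof of the Corollary.* The kernel in degree $p$ has dimension equal to the $p$-th Betti number, which is the number of infinite bars. There are no finite bars of degree $n$, since proper open subsets of $M$ have $H_n=0$. Only finitely many bars are longer than $\ell$, so there is $\varepsilon_0>0$ such that no bar length lies in $(\ell,\ell+2\varepsilon_0]$. For $0<\varepsilon\le\varepsilon_0$, parts (a) and (c), in degrees $p$ and $p-1$, give the asserted count and limits. ∎

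## 5. Proof of Theorem B

We use the classical fact that a chain of degree-two mapping cylinders has exponentially large fillings. We place such a chain, with about $\delta^{-n}$ links, at the bottom of a well of width $\delta$. Constants in this section are independent of the parameters $L$, $\delta$, $\varepsilon$ and $h$.

### 5.1 A contractible complex

Choose a small flat polygonal circle $\gamma_F$ in the interior of each facet $F$ of the unit cubical tiling of $\mathbb R^n$. Make these choices invariant under integer translations.

For distinct facets $F,F'$ of a unit cube, there is a compact polyhedron in the cube, called a *block*, with two properties:

- it meets the boundary of the cube exactly in $\gamma_F\cup\gamma_{F'}$;
- it deformation retracts onto $\gamma_{F'}$, and the retraction has degree $\pm2$ on $\gamma_F$.

To construct it, take the standard Möbius band in $\mathbb R^3$, with transverse coordinate $s\in[-1,1]$, and lift it to $\mathbb R^3\times[0,1]$ with last coordinate $|s|$. Its core and its boundary lie at the two ends, and both are unknotted. Append traces of isotopies that carry them to flat circles. Place a piecewise linear copy in a tube from $F$ to $F'$. This is where we use $n\ge4$.

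Fix one block for each ordered pair of distinct facets. For each facet fix also a *cap*, namely the cone over $\gamma_F$ from the centre of the cube. Choose a $\mathbb Z^n$-periodic triangulation that refines the cubes and in which all translates of these blocks, caps and circles are subcomplexes. Subdivide it barycentrically, so that every union of them is a full subcomplex.

For an integer $L\ge2$, put $N=L^n-2$. Order the unit cubes of $[0,L]^n$ as $Q_0,\dots,Q_{N+1}$, with consecutive cubes sharing a facet. Let $\gamma_i$ be the circle in $Q_i\cap Q_{i+1}$. For $1\le i\le N$, place in $Q_i$ the block from $\gamma_{i-1}$ to $\gamma_i$. Cap $\gamma_N$ in $Q_{N+1}$.

The union $X$ lies in the interior of $[0,L]^n$. Retracting the blocks in order shows that $X$ is contractible. Orient the circles so that $\gamma_{i-1}$ is homologous to $2\gamma_i$ in the $i$-th block.

On $\gamma_i$, take the simplicial $1$-cochain that is uniformly distributed with total $2^{-i}$. These cochains extend to a cocycle on each block, because their periods satisfy the block's homology relation. There are finitely many block types, so the extensions can be chosen uniformly bounded. Extend by zero to the remaining edges of the cap. The Whitney form $\omega_X$ of this cochain satisfies
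$$|\omega_X|\le C,\qquad \int_{\gamma_0}\omega_X=1,\qquad |d\omega_X|\le C2^{-N},\tag{9}$$
and it is closed away from the cap.

### 5.2 One well

Let $\psi$ be the piecewise affine function equal to $1$ at the vertices of $X$ and $0$ at all other vertices. A point with $0<\psi(x)<1$ can be written as
$$x=\psi(x)x^++(1-\psi(x))x^-,$$
where $x^+\in X$ and $x^-$ lies in the face spanned by the other vertices of its simplex. Put $x^+=x$ on $X$. The retraction $\mathsf r(x)=x^+$ has uniformly bounded derivative on $\{\psi\ge1/10\}$.

The vector field $Y=x^+-x^-$ is uniformly locally Lipschitz on $\{1/10\le\psi\le9/10\}$, and $d\psi(Y)=1$ almost everywhere there. Convolve $\psi$ with a sufficiently narrow fixed mollifier. The resulting smooth function $\tilde\psi$ satisfies
$$|\tilde\psi-\psi|<1/20,\qquad d\tilde\psi(Y)>0\ \text{ on }\{1/5\le\psi\le4/5\}.$$
For $t\in[1/2,2/3]$, the set $\{\tilde\psi>t\}$ therefore meets each segment $[x^-,x^+]$ in an interval ending at $x^+$. So it deformation retracts onto $X$ and is contractible.

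Fix a smooth function $\kappa$ that is $0$ on $(-\infty,1/2]$, is $1$ on $[2/3,\infty)$, and is strictly increasing in between. Fix a smooth cutoff $\chi$ that is $0$ on $(-\infty,1/5]$ and $1$ on $[2/5,\infty)$. Define
$$F=-\varepsilon\,\kappa(\tilde\psi),\qquad \omega=\chi(\psi)\,\mathsf r^*\omega_X.$$
Rescale space by $\delta$ and place the resulting cube, of side $L\delta$, in a fixed coordinate ball of $M$. Let $f$ be any continuous function that equals the rescaled $F$ on this cube.

The function $F$ vanishes where $\psi\le2/5$. By (9),
$$\|d\omega\|^2\le C\delta^{-4}\big(4^{-N}e^{2\varepsilon/h}+1\big).$$

We next bound the distance from $\omega$ to the closed forms. Before rescaling, mollify the current of integration over $\gamma_0$ at a small fixed scale. This gives a bounded divergence-free vector field $J$, supported where $F=-\varepsilon$ and $d\omega=0$. We have $\int\omega(J)=1$. On the other hand, $\int\zeta(J)=0$ for every closed $L^2$ one-form $\zeta$ on the coordinate ball, because such a form is exact. Cauchy–Schwarz and rescaling give
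$$\operatorname{dist}(\omega,\ker d)^2\ge c\,\delta^{n-2}e^{2\varepsilon/h}.$$
Using the projection of $\omega$ onto $(\ker d)^\perp$ as a test form, we obtain, for $h\le1$,
$$\lambda_1^{(1)}(h)\le C\delta^{-n-2}\big(4^{-L^n}+e^{-2\varepsilon/h}\big).\tag{10}$$

### 5.3 Infinitely many wells

Take $\delta_k=2^{-k}$ and $L_k=\lfloor2^k/k^2\rfloor$. Since $L_k\delta_k\le k^{-2}$, disjoint cubes of these sizes fit in the coordinate ball for all $k\ge k_0$. Let $F_k$ be the well of depth $\varepsilon_k$ in the $k$-th cube, and set $f=\sum_kF_k$.

For $t\le0$, the set $\{f<t\}$ is a disjoint union of contractible open sets. For $t>0$ it is $M$. Hence $f$ has no finite bar of degree one. Moreover, (10) holds for every $k$.

For (a), take $\varepsilon_k=\delta_k^\theta$. The $F_k$ are uniformly $\theta$-Hölder, and so is $f=\inf_kF_k$. Choose $k$ with $\delta_k\le h^{1/(n+\theta)}<2\delta_k$. Then
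$$\min(L_k^n,\varepsilon_k/h)\ge c\,h^{-n/(n+\theta)}|\log h|^{-2n},$$
and (10) proves (a).

For (b), take $\varepsilon_k=2^{-k^{3/2}}$. The bounds $\|F_k\|_{C^s}\le C_s\varepsilon_k2^{ks}$ are summable for every $s$, so $f$ is smooth. Choose $k=\lfloor(\frac12\log_2(1/h))^{2/3}\rfloor$. Then $\varepsilon_k/h\ge h^{-1/2}$ and $L_k^n/|\log h|\to\infty$. Now (10) proves (b). ∎

## 6. Proof of Theorem C

We work in unweighted $L^2(M)$, with $d_h=hd+\alpha\wedge$.

### Step 1. The small spectral subspace

Near $x\in Z_p$, take $g$-normal coordinates $\xi$ that diagonalize the Hessian. Let $G_x$ be the form
$$(\pi h)^{-n/4}|\mu_1\cdots\mu_n|^{1/4}\exp\Big(-\frac1{2h}\sum_i|\mu_i|\xi_i^2\Big)\,d\xi_1\wedge\dots\wedge d\xi_p,$$
multiplied by a fixed cutoff near $x$.

We use the standard harmonic approximation; see [HS], and [Sh] for closed one-forms. It provides $c>0$ such that, for small $h$, the spectral subspace $\mathcal F^p$ of $\Delta_h$ for $[0,ch]$ has an orthonormal basis $(u_x)_{x\in Z_p}$ with $\|u_x-G_x\|_2\to0$. The spaces $\mathcal F^p$ form a subcomplex.

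We have $\Delta_h=h^2\nabla^*\nabla+|\alpha|^2+O(h)$, where the last term has order zero. Semigroup domination [HSU] gives
$$|e^{-\Delta_h/h}u|\le C\,e^{-h\Delta_0}|u|,$$
where $\Delta_0$ is the nonnegative scalar Laplacian. The operator $e^{\Delta_h/h}$ has norm at most $e^c$ on $\mathcal F^p$. The scalar heat kernel bound therefore yields
$$\|u\|_\infty\le Ch^{-n/4}\|u\|_2,\qquad u\in\mathcal F^p.\tag{11}$$

Near any zero, substitute $\xi=\sqrt h\,\zeta$ and multiply the coefficients of forms by $h^{n/4}$. In these variables, $\Delta_h/h$ is uniformly elliptic with locally uniformly smooth coefficients. Apply (11) to $u_x$ and to $\Delta_hu_x/h$. Interior elliptic estimates then give local $C^1$ bounds for the rescaled $u_x$. So their $L^2$ convergence is locally uniform. The limit is the rescaled Gaussian at $x$, and is zero at the other zeros.

### Step 2. Integration is almost isometric

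We use [BH, Theorem 1] for the pair $(\alpha,g')$. The unstable manifold $W_x$ has a completion $\hat W_x$, a smooth manifold with corners, with a smooth map $\iota_x:\hat W_x\to M$. The primitive $f_x$ of $\iota_x^*\alpha$ with $f_x(x)=0$ is proper. The codimension-one strata are the products $\mathcal T(x,z)\times W_z$, where $\mathcal T(x,z)$ is the space of trajectories from $x$ to a zero $z$ of lower index. On such a stratum, $\iota_x$ factors through $W_z$.

The function $f_x$ is negative except at $x$, where it has a nondegenerate maximum. Fix $R>V_r$ and a smooth cutoff $\chi$ that is $0$ on $(-\infty,-R-1]$ and $1$ on $[-R,\infty)$. For $x\in Z_p$ and $u\in\mathcal F^p$, define
$$I_x(u)=\int_{\hat W_x}\chi(f_x)\,e^{f_x/h}\,\iota_x^*u,\qquad (\Phi_pu)(x)=(\pi h)^{n/4-p/2}\,w(x)^{1/2}\,I_x(u).$$
The integrand has compact support. By (11), the contribution from outside a fixed neighbourhood of $x$ in $\hat W_x$ is exponentially small.

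Near $x$, rescale by $\sqrt h$. Step 1 and dominated convergence show that $h^{n/4-p/2}I_x(u_{x'})$ tends to $0$ for $x'\ne x$. For $x'=x$ it tends to
$$\pi^{-n/4}|\mu_1\cdots\mu_n|^{1/4}\int_{T_xW_x}\exp\Big(\frac12\sum_i(\mu_i-|\mu_i|)\zeta_i^2\Big)\,d\zeta_1\wedge\dots\wedge d\zeta_p.$$
The integrand depends only on $\zeta_1,\dots,\zeta_p$. The Hessian is negative definite on $T_xW_x$, so this space projects isomorphically onto those coordinates. The limit is therefore $\pm\pi^{p/2-n/4}w(x)^{-1/2}$.

After adjusting the signs of the $u_x$, the matrix of $\Phi_p:\mathcal F^p\to\mathbb R^{Z_p}$ is
$$\Phi_p=1+o(1).\tag{12}$$

### Step 3. The differential

Let $y\in Z_{p+1}$ and $u\in\mathcal F^p$. We apply Stokes' theorem, using
$$e^{f_y/h}\iota_y^*d_hu=h\,d\big(e^{f_y/h}\iota_y^*u\big).$$
The term containing $d\chi$ is $O(e^{-R/h}\|u\|_\infty)$. Boundary strata over zeros of index less than $p$ contribute nothing, since the pullback of a $p$-form vanishes there.

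The remaining strata are $\{\gamma\}\times W_x$ with $x\in Z_p$, and only finitely many meet the support of the cutoff. On such a stratum, $f_y=f_x-A(\gamma)$. The cutoffs $\chi(f_y)$ and $\chi(f_x)$ differ only where $f_y<-R$. Hence
$$I_y(d_hu)=h\sum_{x\in Z_p}\ \sum_{\substack{\gamma:y\to x\\A(\gamma)\le R}}\pm\,e^{-A(\gamma)/h}I_x(u)+O\big(e^{-R/h}\|u\|_\infty\big).$$

Write $\Phi_{p+1}d_h\Phi_p^{-1}=\sqrt{h/\pi}\,G$. By (11) and (12),
$$G(y,x)=\sqrt{\frac{w(y)}{w(x)}}\sum_{\substack{\gamma:y\to x\\A(\gamma)\le R}}\pm\,e^{-A(\gamma)/h}+O\big(h^{-C}e^{-R/h}\big).$$
All actions are positive and $R>V_r$. So, for $k\le r$, neither the truncation nor the error affects the coefficient of $e^{-V_k/h}$ in a $k\times k$ minor. Thus
$$\sum_{|I|=|J|=k}(\det G_{I,J})^2=(\Theta_k+o(1))\,e^{-2V_k/h}.\tag{13}$$

### Step 4. The eigenvalues

The Novikov complex computes the Novikov numbers [La]. By Theorem A(a), so does $\mathcal F^*$ for small $h$. The two complexes have the same dimension $|Z_p|$ in each degree. Induction on $p$ shows that their differentials have equal ranks. So $d_h$ has rank $r$ on $\mathcal F^p$, and $\lambda_{r+1}^{(p)}\ge ch$.

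Put $\nu_k=(\pi/h)\lambda^{(p)}_{r+1-k}$ for $1\le k\le r$. The left side of (13) is the squared Hilbert–Schmidt norm of $\bigwedge^kG$. By (12), removing the maps $\Phi_p$ and $\Phi_{p+1}$ changes it by a factor $1+o(1)$. Therefore (3) gives
$$e_k(\nu)=(\Theta_k+o(1))\,e^{-2V_k/h}.\tag{14}$$

By the inequalities in (3), each $\nu_ke^{2b_k/h}$ is bounded above and below by positive constants. Theorem A(a) now identifies $\ell_j^{(p)}$ with $b_{r+1-j}$.

Finally, let $b_{k+1}=\dots=b_{k+m}=b$ be a maximal run. The numbers $\nu_1,\dots,\nu_k$ are exponentially larger than those in the run, and the later ones are exponentially smaller. Hence, for $0\le i\le m$,
$$\frac{e_{k+i}(\nu)}{e_k(\nu)}=(1+o(1))\,e_i(\nu_{k+1},\dots,\nu_{k+m}).$$
By (14), the $i$-th elementary symmetric function of $e^{2b/h}\nu_{k+1},\dots,e^{2b/h}\nu_{k+m}$ tends to $\Theta_{k+i}/\Theta_k$. The roots of a monic polynomial depend continuously on its coefficients. So these $m$ numbers tend to the roots stated in the theorem, and those roots are positive. ∎
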